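\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Algebraicity of the Kazhdan--Patterson Theta Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theta functions on the $n$-fold covers of $GL_n$, and on suitable $n$-fold covers of $GL_{n-1}$, have unique Whittaker models. Kazhdan and Patterson used this to express their Fourier coefficients by Gauss sums, up to one global constant which compares these coefficients with the constant term. Over number fields this constant appears to have been evaluated only for covers of degree at most three. We determine its absolute value for every $n\geq3$ and every number field containing the $n$-th roots of unity. If the field is Galois over $\mathbb{Q}$ or is a CM field, we determine the constant up to sign, and we prove that a theta function with algebraic constant term has algebraic Fourier coefficients. For these fields we also evaluate, up to an algebraic factor, the multiple residues of the $n$-th order Weyl group multiple Dirichlet series of types $A_{n-2}$ and $A_{n-1}$.
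\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq 3$, and let $F$ be a number field in which the group $\mu_n$ of $n$-th roots of unity has order $n$. The theta functions on an $n$-fold cover of $GL_r$ over $F$ are the residues of the Borel Eisenstein series. Their constant terms are residues of intertwining operators, and so are explicit. Their non-degenerate Fourier coefficients are residues of Dirichlet series formed from Gauss sums. These series have no Euler product, and their residues are hard to compute. In this paper we compare the two kinds of coefficient in the cases where the Whittaker model is unique.

The first case is $r=2$, $n=3$, $F=\mathbb{Q}(\mu_3)$. The theta function was introduced by Kubota \cite{Ku}, and its full expansion was found by Patterson \cite{Pa1}; see also \cite{Pa2}. It has two features. The coefficients are essentially cubic Gauss sums. Moreover, if the constant term is $y^{2/3}$ and the other terms are written using the function $yK_{1/3}(4\pi y)$, then all the coefficients are algebraic numbers. The second feature is the source of the factor $(2\pi)^{2/3}/\Gamma(2/3)$ in the bias of cubic Gauss sums at primes, which was proved conditionally by Dunn and Radziwi\l\l\ \cite{D-R} and has been announced unconditionally in \cite{O}.

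Deligne \cite{De} traced the first feature to the uniqueness of the local Whittaker models. Kazhdan and Patterson \cite{K-P} proved this uniqueness for $r=n$, and for suitable covers with $r=n-1$, and so extended the first feature to every $n$ and $F$. However, uniqueness determines the global Whittaker functional only up to a scalar, and therefore says nothing about the second feature. We call this scalar the {\sl Kazhdan--Patterson constant}. For the cubic cover of $GL_3$ over $\mathbb{Q}(\mu_3)$ the expansion was worked out by Proskurin (see \cite{Pr}) and by Bump and Hoffstein \cite{B-H}. Over a rational function field the Dirichlet series are rational functions, and residues may be computed directly, as in Hoffstein \cite{Ho}. For number fields and $n\geq4$ there are numerical studies on $GL_2$ \cite{E-P, Br-H}, but we know of no case in which the Kazhdan--Patterson constant has been evaluated.

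Our goal is to extend the second feature to all $n$. In Theorem~\ref{thm1} we give an exact formula which determines the absolute value of the constant, for all $n$ and $F$. In Theorem~\ref{thm2} we suppose that some automorphism of $F$ acts on $\mu_n$ by inversion. This holds for $\mathbb{Q}(\mu_n)$, for every $F$ which is Galois over $\mathbb{Q}$, and for every CM field. We then determine the constant up to sign, and prove that {\sl a theta function with algebraic constant term has algebraic Whittaker coefficients}. It follows (Theorem~\ref{thm3}) that the multiple residue of the associated Weyl group multiple Dirichlet series is an algebraic multiple of
\begin{equation}\label{period}
\Omega=\frac{\zeta^*(1)^{r-1}}{\zeta(2)\cdots\zeta(r)}\,
\prod_{h=1}^{r-1}\Big(\pi^{-h/n}\,\Gamma(h/n)\Big)^{(r-h)d}.
\end{equation}
Here $\zeta$ is the Dedekind zeta function of $F$, $\zeta^*(1)$ is its residue, and $2d=[F:\mathbb{Q}]$. For fields with no such automorphism our results are incomplete: we obtain the absolute value of the constant but not its argument.

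The proof computes the $L^2$ norm of a theta function twice, once from its constant term and once from its Whittaker coefficient. In rank one, the use of the Rankin--Selberg method for this purpose goes back to Patterson. For cusp forms on $GL_r$ the second computation is due to Jacquet and Shalika \cite{J-S}; see also Lapid and Mao \cite{L-M}. For theta functions of higher rank there are two obstacles. The Rankin--Selberg integral diverges in general, and the degenerate terms in the Fourier expansion involve the theta functions of smaller groups, whose coefficients are unknown. We remove both by a choice of data at one finite place. With this choice the theta function decays rapidly in every direction in which the Eisenstein series grows. A count of partitions then shows that the two expressions for the norm contain the same zeta values, and these cancel. At the infinite places the gamma factors combine into a product of sines.

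\section{Notations and Preliminaries}

\subsection{Basic Notations}
The field $F$ has $d$ infinite places, all complex. Let $\A=F_\infty\times\A_f$ be its ring of adeles. At a complex place $|z|=z\bar z$. At a finite place $v$, let $O_v$ be the ring of integers, $q=q_v$ the order of the residue field, and $\zeta_v(s)=(1-q^{-s})^{-1}$. Let $\psi$ be the standard character of $F\backslash\A$, obtained from that of $\mathbb{Q}$ by the trace, so that $\psi_v(z)=e^{2\pi i(z+\bar z)}$ for $v|\infty$. We regard $\Qb$ as a subfield of $\C$.

Let $G=GL_r$, with center $Z$, Borel subgroup $TN$, long Weyl element $w_0\in G(F)$, and standard maximal compact subgroup $K=\prod K_v$. Let $U_i$ be the unipotent radical of the standard parabolic subgroup of type $(i,r-i)$. Let $P$ be the stabilizer of the row vector $e_r=(0,\dots,0,1)$. For $u\in N$ put $\psi(u)=\psi(\sum u_{i,i+1})$. If $s\in\C^r$ has sum zero and $t\in T$, write $t^s=\prod|t_i|^{s_i}$. Put $\rho=(\frac{r-1}{2},\dots,\frac{1-r}{2})$ and $D=r(r-1)/2$.

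Let $\tG(\A)=G(F_\infty)\times\tG(\A_f)$ be the $n$-fold cover of \cite{K-P} with twisting parameter $c\in\mathbb{Z}/n\mathbb{Z}$. We fix an embedding of $\mu_n$ in $\C^\times$, and speak of genuine functions with respect to it. The groups $G(F)$, $N(\A)$, and $K_v$ for $v\nmid n$, lift to the cover in the usual way. Throughout the paper we assume that
\begin{equation}\label{cases}
r=n,\qquad\text{or}\qquad r=n-1\ \text{ and }\ 2(c+1)\equiv0 \bmod n.
\end{equation}
We put $e=n$ in the first case and $e=1$ in the second.

The letter $S$ denotes a finite set of places which contains the infinite places, those dividing $n$ or the different, and those where the data under discussion are ramified. We write $\Sigma$ for the set of finite places in $S$, $F_\Sigma=\prod_{v\in\Sigma}F_v$ and $K^S=\prod_{v\notin S}K_v$. The partial zeta function is $\zeta^S$ and its residue is $\zeta^{S,*}(1)$.

We give $F_v$ its self-dual measure. On $N(F_v)$, $P(F_v)$ and $G(F_v)$ we use the right Haar measures
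$$\prod du_{i,j},\qquad |\det p|^{1-r}\prod dp_{i,j},\qquad |\det g|^{-r}\prod dg_{i,j}.$$
On $N(\A)$ we use the product measure. On $G(\A)$, and in the same way on $P(\A)$, we use the Tamagawa measure
\begin{equation}\label{tamagawa}
dg=\zeta^{S,*}(1)^{-1}\prod_{v\in S}dg_v\prod_{v\notin S}\zeta_v(1)\,dg_v.
\end{equation}
Let $G(\A)^1$ be the kernel of $|\det|$, with the measure obtained by dividing $dg$ by $dt/t$. Then $[G]=G(F)\backslash G(\A)^1$ has volume one. Inner products $\langle\ ,\ \rangle$ and norms are taken over $[G]$.

\subsection{The Archimedean Whittaker Function}
Let $\phi^0_s$ be the function on the linear group given by $\phi^0_s(utk)=t^{s+\rho}$. On $GL_r(\C)$ put
$$J_s(g)=\int\limits_{N(\C)}\phi^0_s(w_0ug)\,\overline{\psi}(u)\,du,\qquad
\cW_s=\prod_{i<j}\Gamma_\C(1+s_i-s_j)\cdot J_s,$$
where $\Gamma_\C(z)=2(2\pi)^{-z}\Gamma(z)$. By Jacquet \cite{J}, $\cW_s$ extends to an entire function of $s$ which is symmetric in the $s_i$. Let $\delta=\diag(1,-1,1,\dots)$. Conjugation by $\delta$ replaces $\psi$ by $\overline{\psi}$. Hence for real $s$ the function $\cW_s$ is real on positive diagonal matrices. We write $\cW$ for the function $\prod_{v|\infty}\cW_{\rho/n}(g_v)$ on $G(F_\infty)$. When $r=2$ one has $\cW_{\rho/n}(\diag(y,1))=4yK_{1/n}(4\pi y)$, so up to a rational factor this is the classical normalization.

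\section{Theta Representations}

\subsection{Definition and Basic Properties}\label{sec31}
The facts recalled here are in \cite{K-P}, Sections I.2 and II.1. Let $C$ be the center of $\widetilde{T}(\A)$. It is the inverse image of $T(\A)^n$ if $r=n$, and of $T(\A)^nZ(\A)$ if $r=n-1$. Fix a genuine character $\omega$ of $C$ of finite order, which is trivial on $C\cap T(F)$ and on the lifts of the elements $\alpha^\vee(x^n)$, for all roots $\alpha$ and ideles $x$. These elements generate the kernel of the determinant on the image of $C$. So any two choices of $\omega$ differ by $\chi\circ\det$, where $\chi$ is a Hecke character of finite order.

Let $I(s)$ be the space of smooth genuine functions on $N(\A)T(F)\backslash\tG(\A)/K_\infty$ such that $\phi(tg)=\omega(t)t^{s+\rho}\phi(g)$ for $t\in C$. There is an invariant pairing of $I(s)$ with $I(-\bar s)$, given by
$$(\phi,\phi')=\int\limits_K\ \int\limits_{T(F)\backslash T(\A)^1}\phi(tk)\,\overline{\phi'(tk)}\,dt\,dk,$$
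where both measures have mass one. For $\phi\in I(\rho/n)$, let $\phi_s\in I(s)$ be the function which agrees with $\phi$ above $T(\A)^1K$. Let $E(\phi_s)$ be its Eisenstein series, and let $M(w,s)$ be the standard intertwining operators. For a function $f$ of $s$ write
$$\Res f=\lim_{s\to\rho/n}\ \prod_{i=1}^{r-1}(s_i-s_{i+1}-1/n)\cdot f(s).$$

\begin{definition}
The space of theta functions is $V=\{\Res E(\phi_s)\mid\phi\in I(\rho/n)\}$.
\end{definition}

Thus $V$ is the space of $K_\infty$-fixed vectors in the theta representation. It consists of square-integrable functions, and it is an irreducible representation $\otimes_{v<\infty}V_v$ of $\tG(\A_f)$. Its members are concentrated on the Borel subgroup. The constant term of $\theta=\Res E(\phi_s)$ along $N$ is
$$\theta_N=\Res M(w_0,s)\phi_s\in I(-\rho/n),$$
and it determines $\theta$.

If $\phi$ is fixed by $K^S$ and $g\in\tG(F_\Sigma)$, the Gindikin--Karpelevich formula gives
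\begin{equation}\label{gk}
M(w_0,s)\phi_s(g)=\prod_{i<j}\frac{\zeta^S(n(s_i-s_j))}{\zeta^S(1+n(s_i-s_j))}
\Big(\frac{2\pi}{s_i-s_j}\Big)^d\int\limits_{N(F_\Sigma)}\phi_s(w_0ug)\,du.
\end{equation}
Let $m_\Sigma=\int_{N(F_\Sigma)}\phi^0_\rho(w_0u)\,du$, a positive algebraic number, and put
\begin{equation}\label{kappa}
\kappa=m_\Sigma\,\frac{\zeta^{S,*}(1)^{r-1}}{\zeta^S(2)\cdots\zeta^S(r)}\prod_{i<j}\Big(\frac{2\pi}{j-i}\Big)^d.
\end{equation}
By the case $n=1$ of \eqref{gk}, $\kappa$ is the residue at $\rho$ of the spherical Eisenstein series on the linear group. In particular it does not depend on $S$. Define an intertwining operator $A:I(\rho/n)\to I(-\rho/n)$ by
\begin{equation}\label{defA}
\Res M(w_0,s)\phi_s=n^{dD+1-r}\kappa\,A\phi.
\end{equation}
Taking the residue in \eqref{gk}, we see that $A$ is given by a local integral:
\begin{equation}\label{localA}
A\phi(g)=m_\Sigma^{-1}\int\limits_{N(F_\Sigma)}\phi(w_0ug)\,du,\qquad g\in\tG(F_\Sigma).
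\end{equation}

\begin{definition}
A function in $I(\pm\rho/n)$ is arithmetic if its values on $\tG(\A_f)$ are algebraic. A function $\theta\in V$ is arithmetic if $\theta_N$ is.
\end{definition}

\begin{lemma}\label{lem1}
The arithmetic theta functions form a $\Qb$-structure on $V$ which is stable under $\tG(\A_f)$. If $\theta$ is arithmetic, then $\theta_N=A\phi$ for some arithmetic $\phi$, and $(\phi,A\phi)$ is algebraic.
\end{lemma}

\begin{proof}
Fix a small compact open subgroup $K'$ of $G(\A_f)$, lifted to the cover. The set of double cosets $N(\A)T(F)C\backslash\tG(\A)/K_\infty K'$ is finite. The space $I(\pm\rho/n)^{K'}$ has a basis of functions, each supported on one double coset and equal to $1$ at a representative in $\tG(\A_f)$. The nonzero values of such a function on $\tG(\A_f)$ are roots of unity times rational powers of positive rationals. Hence the arithmetic functions form a $\Qb$-structure on $I(\pm\rho/n)$. The pairing of two of them is a finite sum of algebraic numbers.

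Next we show that $A$ preserves arithmetic functions. Any $g\in\tG(\A_f)$ lies in $\tG(F_\Sigma)K^S$ for large $S$, so we may use \eqref{localA}. That integral is a composition of rank one integrals over the fields $F_v$. In each of them the integral over a shell $|y|=q^k$ is a finite sum. For large $k$ it is multiplied by $q^{-h}$ when $k$ increases by $n$, where $h\geq1$ is the height of the corresponding root. So each integral is a finite sum plus finitely many geometric series, and is algebraic. Since $\theta\mapsto\theta_N$ is an isomorphism of $V$ with the image of $A$, the Lemma follows by linear algebra.
\end{proof}

\subsection{Whittaker Coefficients}\label{sec32}
For $\theta\in V$ let
$$W_\theta(g)=\int\limits_{N(F)\backslash N(\A)}\theta(ug)\,\overline{\psi}(u)\,du.$$
Each archimedean component of the theta representation is the irreducible spherical principal series with parameter $\rho/n$. By the uniqueness of its Whittaker model we may write
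$$W_\theta(g_\infty g)=\cW(g_\infty)\,\tau_\theta(g),\qquad g_\infty\in G(F_\infty),\ g\in\tG(\A_f).$$
The numbers $\tau_\theta(g)$ are the {\sl Whittaker coefficients} of $\theta$.

We use the following theorem of Kazhdan and Patterson: under the assumption \eqref{cases}, the space of Whittaker functionals on $V_v$ has dimension one for every finite $v$, and $W_\theta$ is not identically zero. See \cite{K-P}, Corollary I.3.6 for $v\nmid n$, and Section II.2 for the remaining places and the global statement. Thus $\tau_\theta$ is a product of local Whittaker functions when $\theta$ is factorizable.

We note two consequences. First, an element $z$ above $Z(\A)$ commutes with $N(\A)$, so it acts on the Whittaker functional by a scalar. Since $z^n$ is central and acts by a root of unity,
\begin{equation}\label{center}
|W_\theta(zg)|=|W_\theta(g)|.
\end{equation}
Second, $\psi$ takes algebraic values on $\A_f$, and the formation of $(N(\A_f),\psi)$-coinvariants commutes with extension of scalars. So $V$ has a nonzero Whittaker functional $\lambda_0$ which is algebraic on arithmetic vectors. There is then a number $\gamma\in\C^\times$ such that
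\begin{equation}\label{gamma}
\tau_\theta(g)=\gamma\,\lambda_0(g\cdot\theta)\qquad\text{for all }\theta\in V,\ g\in\tG(\A_f).
\end{equation}
This is the Kazhdan--Patterson constant. Its class in $\C^\times/\Qb^\times$ does not depend on $\lambda_0$.

Let $V_v^0$ be the space of $\xi\in V_v$ such that $p\xi$ has zero image in the Jacquet module $(V_v)_{U_i}$, for all $p\in\widetilde{P}(F_v)$ and $1\leq i<r$. This is the bottom piece of the Bernstein--Zelevinsky filtration (\cite{B-Z}, Section 5; for covers see \cite{K-P}, Section I.5). It is nonzero because $V_v$ is generic, and the Whittaker functions of its members have compact support on $N(F_v)\backslash\widetilde{P}(F_v)$. We say that $\theta\in V$ is {\sl $P$-cuspidal at $v$} if it lies in $V_v^0\otimes\bigotimes_{v'\neq v}V_{v'}$.

\section{Two Expressions for the Norm}

\subsection{The Constant Term}
The first expression follows from the argument by which Langlands computed the volume of a fundamental domain \cite{La}. We recall it in order to fix the constant.

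\begin{proposition}\label{prop1}
If $\theta\in V$ and $\theta_N=A\phi$, then $\|\theta\|^2=n^{r-1-dD}\,(\phi,A\phi)$.
\end{proposition}

\begin{proof}
By \eqref{defA} it is enough to show that $\|\theta\|^2=\kappa\,(\phi,\theta_N)$ when $\theta=\Res E(\phi_s)$.

Consider sections $\Phi(s)\in I(s)$ which are finite combinations of flat sections, with entire coefficients that decrease rapidly in vertical strips. Put
$$\Psi_\Phi=\int\limits_{\re s=2\rho}E(\Phi(s))\,ds,\qquad ds=\prod_{i=1}^{r-1}\frac{d(s_i-s_{i+1})}{2\pi i}.$$
These functions are square-integrable, and $\theta$ lies in their closed span. Unfolding gives
\begin{align}
\langle\Psi_\Phi,\theta\rangle&=\kappa_0\,(\Phi(\rho/n),\theta_N),\label{ip1}\\
\langle\Psi_\Phi,\Psi_{\Phi'}\rangle&=\kappa_0\int\limits_{\re s=2\rho}\sum_w\big(M(w,s)\Phi(s),\Phi'(-w\bar s)\big)\,ds.\label{ip2}
\end{align}
See \cite{M-W}, Chapter II, where covering groups are included. The constant $\kappa_0$ comes from writing the measure on $G(\A)^1$ in Iwasawa coordinates, so it does not depend on $n$.

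For $t>0$ put $\Phi_t(s)=\exp\big(t\sum_i(s_i^2-\rho_i^2/n^2)\big)\,\phi_s$. Take $\Phi=\Phi_t$ in \eqref{ip2}, and move each variable $s_i-s_{i+1}$ to a line slightly to the left of $1/n$. In this region the operators $M(w,s)$ grow at most polynomially, and their only singularities are simple poles along $s_i-s_{i+1}=1/n$. Only $M(w_0,s)$ has all $r-1$ of these poles. The full residue is
$$\kappa_0\,(\theta_N,\Phi'(\rho/n))=\langle\theta,\Psi_{\Phi'}\rangle.$$
Every other term is an integral over a contour whose real part is shorter than $\rho/n$, because the fundamental weights have positive inner products. Such a term tends to zero as $t\to\infty$. In the same way $\|\Psi_{\Phi_t}\|^2=\langle\Psi_{\Phi_{2t-1}},\Psi_{\Phi_1}\rangle$ stays bounded. Hence $\Psi_{\Phi_t}$ tends weakly to $\theta$, and \eqref{ip1} gives $\|\theta\|^2=\kappa_0(\phi,\theta_N)$.

This argument also applies to the linear group, with $\phi=\phi^0_\rho$. There the residue is the constant function $\kappa$, and we obtain $\kappa^2=\kappa_0\kappa$. So $\kappa_0=\kappa$.
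\end{proof}

\subsection{The Whittaker Coefficient}
From now until Theorem~\ref{thm3}, $s$ denotes a single real variable.

\begin{proposition}\label{prop2}
Suppose that $\theta\in V$ is $P$-cuspidal at a finite place $v_0$. Then
$$\lim_{s\to1^+}(s-1)\int\limits_{N(\A)\backslash P(\A)}|W_\theta(p)|^2\,|\det p|^{s-1}\,dp=\|\theta\|^2.$$
\end{proposition}

\begin{proof}
Take $S$ containing $v_0$. For $v\in\Sigma$ choose a small compact open subgroup $K'_v$ whose lift fixes $\theta$, and put $K'=K_\infty K^S\prod_{v\in\Sigma}K'_v$. Define $f=\prod f_v\geq0$ on $\A^r$ as follows. For $v\in\Sigma$, $f_v$ is the characteristic function of $e_rK'_v$. For $v\notin S$ it is that of $O_v^r$. For $v|\infty$ it is smooth, $K_v$-invariant and compactly supported. We scale one archimedean factor so that $\int f(x)\,dx=1$.

Identify $t>0$ with the idele of norm $t$ whose finite components are $1$ and whose infinite components are positive and equal. For $g\in G(\A)^1$ and $1<s<2$ put
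$$\mathcal{E}(g,s)=r\int_0^\infty\sum_{0\neq x\in F^r}f(txg)\,t^{rs}\,\frac{dt}{t},\qquad
R(s)=\int\limits_{[G]}|\theta(g)|^2\,\mathcal{E}(g,s)\,dg.$$
By Poisson summation, $(s-1)\mathcal{E}(g,s)\to1$ as $s\to1^+$ for each $g$. All integrands below are non-negative, so we may unfold before knowing that $R(s)$ is finite. This gives
$$R(s)=\int\limits_{P(F)\backslash G(\A)}|\theta(g)|^2f(e_rg)|\det g|^s\,dg
=\int\limits_{\A^r}f(x)\int\limits_{P(F)\backslash P(\A)}|\theta(pg_x)|^2\,|\det pg_x|^{s-1}\,dp\,dx,$$
where $g_x\in G(\A)$ has bottom row $x$. For almost all $x$ in the support of $f$ we may take $g_x=z_xk_x$ with $k_x\in K'$ and $z_x\in Z(\A)$, where $z_x$ is trivial at $\Sigma$ and $|\det z_x|$ is bounded. The function $p\mapsto\theta(pz_x)$ on $\widetilde{P}(\A)$ has zero constant term along each $U_i$. Expand it along the columns of $N$, starting with the last, and apply Parseval's identity at each step. No degenerate terms occur. Using \eqref{center} we obtain
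$$R(s)=\int\limits_{\A^r}f(x)\,|\det z_x|^{s-1}\,dx\ \int\limits_{N(\A)\backslash P(\A)}|W_\theta(p)|^2\,|\det p|^{s-1}\,dp.$$
The first factor tends to $1$ as $s\to1^+$. By dominated convergence, it remains to bound $(s-1)|\theta|^2\mathcal{E}$ by an integrable function independent of $s$.

Let $g$ lie in a Siegel set. Then $g=ag'$, where $g'$ lies in a fixed compact set and $a=\diag(a_1,\dots,a_r)$ satisfies $a_i>0$, $\prod a_i=1$ and $a_i\gg a_{i+1}$. Let $j=j(g)$ be the largest index for which there is a vector $y\in F_{v_0}^r$ with
$$y_1=\dots=y_{j-1}=0,\qquad yg_{v_0}\in e_rK'_{v_0}.$$
We claim that for every $B>0$,
\begin{equation}\label{bounds}
(s-1)\,\mathcal{E}(g,s)\ll(a_1/a_j)^{2r},\qquad
|\theta(g)|\ll_B a^{\rho-\rho/2n}\,(a_1/a_j)^{-B}.
\end{equation}

For the first bound, suppose that $f(txg)\neq0$. Then each $ta_mx_m$ lies in a fixed compact subset of $\A$. So there are $O(\max(1,(ta_m)^{-1}))$ possible values of $x_m$, and $x_m\neq0$ forces $ta_m\ll1$. By the definition of $j$, one of $x_1,\dots,x_j$ is nonzero. Hence $ta_j\ll1$, and the number of possible $x$ is
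$$\ll(ta_j)^{-(j-1)}\prod_{m\geq j}(ta_m)^{-1}=t^{-r}\prod_{m<j}\frac{a_m}{a_j}\ll t^{-r}(a_1/a_j)^r.$$
Integrating over $t\ll a_j^{-1}$ gives $(s-1)\mathcal{E}(g,s)\ll(a_1/a_j)^r\,a_j^{-r(s-1)}$. Since $a_1\gg1$, the first bound follows.

For the second, let $i<j$. The vector $y$ equals $e_rm$ for some $m$ in the Levi subgroup $GL_i(F_{v_0})\times GL_{r-i}(F_{v_0})$. Hence $g_{v_0}\in m^{-1}P(F_{v_0})K'_{v_0}$. Since $m$ normalizes $U_i$ and $\theta$ is $P$-cuspidal at $v_0$, the constant term $\theta_{U_i}$ vanishes at $g$. Now the only cuspidal exponent of $\theta$ is $-\rho/n$. So $\theta$ and each of its derivatives are $O(a^{\rho-\rho/2n})$ on Siegel sets (\cite{M-W}, Lemma I.4.1). By the approximation of a function by its constant term (\cite{M-W}, Lemma I.2.10),
$$|\theta(g)|=|\theta(g)-\theta_{U_i}(g)|\ll_B a^{\rho-\rho/2n}\,(a_i/a_{i+1})^{-rB}.$$
Choosing $i<j$ with $a_i/a_{i+1}$ largest gives the second bound. If $j=1$, the bound on $\theta$ just quoted is all that is needed.

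By \eqref{bounds} with $B=r$ we have $(s-1)|\theta(g)|^2\mathcal{E}(g,s)\ll a^{2\rho-\rho/n}$. This is integrable on the Siegel set, and the Proposition follows.
\end{proof}

\section{Some Local Computations}

For a local Whittaker function $W$ at a place $v$, put
$$L_v(W,s)=\int\limits_{N(F_v)\backslash P(F_v)}|W(p)|^2\,|\det p|^{s-1}\,dp.$$
We evaluate this at the infinite places and at the unramified places. We begin with the former.

\begin{lemma}\label{lem2}
For $v|\infty$, the integral $L_v(\cW_{\rho/n},s)$ is continuous for $s\geq1$, and
$$L_v(\cW_{\rho/n},1)=\prod_{i<j}\frac{2}{n\sin(\pi(j-i)/n)}.$$
\end{lemma}

\begin{proof}
For purely imaginary $\nu$ and self-dual measures, the Jacquet integral is an isometry from the induced model to the Kirillov model. This is a consequence of Fourier inversion; see \cite{F-L-O}, Appendix A. Thus
$$\int\limits_{N\backslash P}|J_\nu(p)|^2\,dp=\int\limits_{N(\C)}|\phi^0_\nu(w_0u)|^2\,du=\prod_{i<j}\frac{2\pi}{j-i}.$$
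Since $\Gamma_\C(1+z)\Gamma_\C(1-z)=z/(\pi\sin\pi z)$, we obtain
$$\int\limits_{N\backslash P}\cW_\nu(p)\,\overline{\cW_{-\bar\nu}(p)}\,dp=\prod_{i<j}\frac{2(\nu_i-\nu_j)}{(j-i)\sin\pi(\nu_i-\nu_j)}.$$
By the standard estimates for Whittaker functions, this integral converges absolutely and locally uniformly when all $|\re\nu_i|<1/2$, also after inserting $|\det p|^{s-1}$ with $s\geq1$. So the identity holds throughout this region. The region contains $\rho/n$ because $r\leq n$, and $\cW_{-\rho/n}=\cW_{\rho/n}$ by symmetry.
\end{proof}

Now let $v\notin S$, let $\varpi$ be a uniformizer, and let $W_v$ be the unramified Whittaker function of $V_v$. To $\lambda\in\mathbb{Z}^r$ attach the vector $l$ with $l_i=\lambda_i+r-i$. We call $l$ {\sl regular} if its entries are distinct modulo $n$, and we put
$$\ell(l)=\sum_{i<j}\Big\lfloor\frac{l_i-l_j}{n}\Big\rfloor.$$
The function $W_v$ is computed in \cite{K-P}, Theorems I.3.5 and I.4.2. We need only its absolute value, for which the result is as follows. We have $W_v(\varpi^\lambda)=0$ unless $\lambda$ is dominant, and then
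$$|W_v(\varpi^\lambda)|^2=(\varpi^\lambda)^{2\rho}\,b(l).$$
Here $b$ is a function on $\mathbb{Z}^r$ which vanishes off the regular vectors. It is multiplied by $q^{r+1-2i}$ when $n$ is added to $l_i$. If $0<l_i-l_{i+1}<n$, it is multiplied by $q^{-1}$ when $l_i$ and $l_{i+1}$ are interchanged. These two rules are the periodicity relation and the Gauss sum relation.

The function $q^{\ell(l)}$ obeys the same two rules. Hence $b(l)q^{-\ell(l)}$ depends only on the set of residues of the $l_i$. If $r=n$ there is only one such set. If $r=n-1$ these sets are translates of one another, and $|W_v|$ is invariant under the center. In both cases $b(l)q^{-\ell(l)}$ is constant on regular vectors. We may therefore normalize by $W_v(1)=1$, and then
\begin{equation}\label{absW}
b(l)=q^{\ell(l)}\qquad\text{for regular }l.
\end{equation}

\begin{lemma}\label{lem3}
For $v\notin S$ we have $L_v(W_v,1)=1$. Moreover
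$$\lim_{s\to1^+}(s-1)\prod_{v\notin S}\zeta_v(1)\,L_v(W_v,s)=\frac{\zeta^{S,*}(1)}{e}.$$
\end{lemma}

\begin{proof}
The volume of $GL_{r-1}(O_v)$ is $\prod_{j=1}^{r-1}\zeta_v(j)^{-1}$. By the Iwasawa decomposition and \eqref{absW},
\begin{equation}\label{sum}
L_v(W_v,s)=\prod_{j=1}^{r-1}\zeta_v(j)^{-1}\sum_l q^{\ell(l)-s|\lambda|}.
\end{equation}
The sum is over regular $l$ with $l_1>\dots>l_r=0$, and $|\lambda|=\sum\lambda_i$.

For $1\leq m<r$, let $k_m$ be the number of integers strictly between $l_{m+1}$ and $l_m$ which are congruent to none of $l_{m+1},\dots,l_r$ modulo $n$. Then $l_m$ is the $(k_m+1)$-st integer above $l_{m+1}$ which avoids these classes. Fewer than $n$ classes are excluded, so $l\mapsto k$ is a bijection onto $\mathbb{Z}_{\geq0}^{r-1}$.

Fix $i$, and remove from the integers in $[0,l_i)$ all those of the form $l_j+nt$ with $j>i$ and $t\geq0$. For each $j$ we remove $1+\lfloor(l_i-l_j)/n\rfloor$ integers, and these sets are disjoint. Exactly $k_m$ of the remaining integers lie between $l_{m+1}$ and $l_m$. Therefore
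$$\lambda_i-\sum_{j>i}\Big\lfloor\frac{l_i-l_j}{n}\Big\rfloor=k_i+\dots+k_{r-1}.$$
Summing over $i$ gives
$$|\lambda|-\ell(l)=\sum_{m=1}^{r-1}m\,k_m.$$
So at $s=1$ the sum in \eqref{sum} equals $\prod_{m=1}^{r-1}\zeta_v(m)$. This proves the first statement.

For $s\geq1$, the terms with $\sum mk_m\geq2$ contribute $O(q^{-2})$ uniformly. The term $k=0$ is $1$. For $k=(1,0,\dots,0)$, the entry $l_1$ is the second integer above $r-2$ which avoids the classes $0,\dots,r-2$. This is $r-1+e$, so $|\lambda|=e$ and the term is $q^{-1-e(s-1)}$. Hence the quotient
$$\zeta_v(1)L_v(W_v,s)\big/\zeta_v(1+e(s-1))$$
is $1+O(q^{-2})$ uniformly for $s\geq1$. It is continuous and equals $1$ at $s=1$. The product of these quotients therefore tends to $1$, and the second statement follows.
\end{proof}

\section{The Absolute Value of the Constant}

We now compare the two expressions for the norm. There is no restriction on $F$ in this section.

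\begin{theorem}\label{thm1}
Assume \eqref{cases}. Let $\theta\in V$ be fixed by $K^S$, and write $\theta_N=A\phi$. Then
\begin{equation}\label{main}
\int\limits_{N(F_\Sigma)\backslash P(F_\Sigma)}|\tau_\theta(p)|^2\,dp
=e\,n^{r-1}\prod_{1\leq i<j\leq r}\Big(\frac12\sin\frac{\pi(j-i)}{n}\Big)^{d}\cdot(\phi,A\phi).
\end{equation}
\end{theorem}

By \eqref{gamma}, the left hand side is $|\gamma|^2$ times an integral over the places in $\Sigma$. The right hand side is a finite sum involving only $\phi$ and the local integrals \eqref{localA}. Thus \eqref{main} determines $|\gamma|$.

\begin{proof}
By the first part of Lemma~\ref{lem3}, the left hand side does not change when $S$ is enlarged. So we may assume that $\Sigma$ has at least two elements.

Suppose first that $\theta=\otimes\xi_v$ is nonzero and factorizable, with $\xi_{v_0}\in V^0_{v_0}$ for some $v_0\in\Sigma$. Write $\tau_\theta=\prod W_{\xi_v}$, where $W_{\xi_v}=W_v$ for $v\notin S$. For $v\in\Sigma$ the function $|\det p|$ is bounded on the support of $W_{\xi_v}$ in $\widetilde{P}(F_v)$. So $L_v(W_{\xi_v},s)$ tends to $L_v(W_{\xi_v},1)\in[0,\infty]$ as $s\to1^+$, by monotone convergence. Factor the integral in Proposition~\ref{prop2} according to \eqref{tamagawa}, and apply Lemmas~\ref{lem2} and~\ref{lem3}. We find that each $L_v(W_{\xi_v},1)$ is finite and nonzero, and that
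\begin{equation}\label{compare}
\frac1e\,\prod_{i<j}\Big(\frac{2}{n\sin(\pi(j-i)/n)}\Big)^d
\int\limits_{N(F_\Sigma)\backslash P(F_\Sigma)}|\tau_\theta(p)|^2\,dp=\|\theta\|^2.
\end{equation}

The inner product on $V$ is a product of invariant inner products on the $V_v$. Given $v\in\Sigma$, take $v_0\neq v$ and let $\xi_v$ vary. Then \eqref{compare} shows that $\xi\mapsto L_v(W_\xi,1)$ is a constant multiple of $\|\xi\|^2$ on all of $V_v$. Hence the two sides of \eqref{compare} are proportional Hermitian forms on $\otimes_{v\in\Sigma}V_v$. They agree on a nonzero vector, so \eqref{compare} holds for every $\theta$ fixed by $K^S$. Finally we insert Proposition~\ref{prop1}. The factors $n^{-dD}$ on the two sides cancel, and \eqref{main} results.
\end{proof}

\section{Algebraicity of the Coefficients}

Our main result is the following.

\begin{theorem}\label{thm2}
Assume \eqref{cases}. Let $\theta\in V$ be a theta function whose constant term takes algebraic values on $\tG(\A_f)$, and let $g\in\tG(\A_f)$.
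\begin{enumerate}
\item The number $|\tau_\theta(g)|$ is algebraic.
\item Suppose that $F$ has an automorphism $\sigma$ which acts on $\mu_n$ by inversion. Then $\tau_\theta(g)$ is algebraic.
\end{enumerate}
\end{theorem}

If $F$ is Galois over $\mathbb{Q}$ or is a CM field, complex conjugation provides such a $\sigma$.

\begin{proof}
By \eqref{gamma} and Lemma~\ref{lem1}, we must show that $|\gamma|$ is algebraic in the first case and that $\gamma$ is algebraic in the second.

Consider the space of vectors in $V$ which are fixed by $K^S$ and are $P$-cuspidal at every $v\in\Sigma$. It is isomorphic to $\otimes_{v\in\Sigma}V_v^0$, so it is nonzero. It is an intersection of subspaces defined over $\Qb$, namely the $K^S$-fixed vectors and translates of the kernels of the maps to Jacquet modules. Hence it contains a nonzero arithmetic vector $\theta_1$. Apply \eqref{main} to $\theta_1$. The integrand is locally constant and compactly supported, and volumes of compact open sets are algebraic. So the left hand side is $|\gamma|^2$ times an algebraic number. The right hand side is algebraic by Lemma~\ref{lem1}, and nonzero by Proposition~\ref{prop1}. This proves the first part.

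For the second part, the Hilbert symbols satisfy $(\sigma x,\sigma y)_{\sigma v}=\sigma((x,y)_v)$. So $\sigma$ induces an automorphism of $\tG(\A)$ which inverts $\mu_n$ and preserves $G(F)$, $N(\A)$, $K_\infty$ and $\psi$. Therefore $\varphi(g)\mapsto\overline{\varphi(\sigma g)}$ takes genuine functions to genuine functions. It carries the Eisenstein series attached to $\omega$ at $s$ to those attached to $\overline{\omega\circ\sigma}$ at $\bar s$. As noted in Section~\ref{sec31}, these two characters differ by a twist. So there is a Hecke character $\chi$ of finite order such that
$$\theta^*(g)=\chi(\det g)\,\overline{\theta(\sigma g)}$$
defines a conjugate-linear bijection of $V$. The constant terms are related by the same formula, so $\theta^*$ is arithmetic when $\theta$ is.

Regard $\delta=\diag(1,-1,1,\dots)$ as an element of $G(F)\subset\tG(\A)$, and write $\delta=\delta_\infty\delta_f$. Changing variables in the Whittaker integral gives
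$$W_{\theta^*}(g)=\chi(\det g)\,\overline{W_\theta(\delta\,\sigma g)}.$$
Choose a positive diagonal matrix $a$ with $\cW_{\rho/n}(a)\neq0$, and take every archimedean component of $g$ equal to $a$. These components are fixed by $\sigma$, the element $\delta_\infty\in K_\infty$ commutes with them, and $\cW_{\rho/n}(a)$ is real. Cancelling the archimedean factors we obtain
\begin{equation}\label{symmetry}
\tau_{\theta^*}(g)=\chi(\det g)\,\overline{\tau_\theta(\delta_f\,\sigma g)},\qquad g\in\tG(\A_f).
\end{equation}
Take $\theta$ arithmetic and $g$ such that the two sides are nonzero. By \eqref{gamma}, the left hand side lies in $\gamma\,\Qb^\times$ and the right hand side in $\bar\gamma\,\Qb^\times$. Thus $\gamma/\bar\gamma$ is algebraic, and so is $\gamma^2=|\gamma|^2\cdot\gamma/\bar\gamma$.
\end{proof}

We close by restating the result in terms of Dirichlet series. Let $s$ again be a vector, and for $\phi\in I(\rho/n)$ put
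$$\mathcal{Z}(\phi,s)=\int\limits_{N(\A_f)}\phi_s(w_0u)\,\overline{\psi}(u)\,du.$$
This is a Dirichlet series in the $r-1$ variables $s_i-s_{i+1}$ whose coefficients are built from $n$-th order Gauss sums. For $r=2$ these series are those of Kubota. In general they are, without their normalizing zeta factors, the Weyl group multiple Dirichlet series of type $A_{r-1}$; see Brubaker, Bump and Friedberg \cite{B-B-F}.

\begin{theorem}\label{thm3}
Assume \eqref{cases}, let $\phi$ be arithmetic, and let $\Omega$ be given by \eqref{period}. Then $|\Res\mathcal{Z}(\phi,s)|/\Omega$ is algebraic. If $F$ has an automorphism which inverts $\mu_n$, then $\Res\mathcal{Z}(\phi,s)/\Omega$ is algebraic. The residue is nonzero for some arithmetic $\phi$.
\end{theorem}

\begin{proof}
The Whittaker coefficient of $E(\phi_s)$ at $g\in G(F_\infty)$ is $\mathcal{Z}(\phi,s)\prod_{v|\infty}J_s(g_v)$. By \eqref{defA} we have $\Res E(\phi_s)=n^{dD+1-r}\kappa\,\theta$, where $\theta_N=A\phi$, so that $\theta$ is arithmetic. Comparing Whittaker coefficients gives
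$$\Res\mathcal{Z}(\phi,s)=n^{dD+1-r}\,\kappa\,\tau_\theta(1)\prod_{i<j}\Gamma_\C\Big(1+\frac{j-i}{n}\Big)^d.$$
Now $\Gamma_\C(1+h/n)$ is a nonzero algebraic multiple of $\pi^{-1-h/n}\Gamma(h/n)$, and there are $r-h$ pairs with $j-i=h$. By \eqref{kappa}, the residue is a nonzero algebraic multiple of $\Omega\,\tau_\theta(1)$. The first two statements follow from Theorem~\ref{thm2}. The last holds because the arithmetic theta functions span $V$ and $V$ is generic.
\end{proof}

{\bf Remarks.} {\bf 1.} For $n=3$, $r=2$ and $F=\mathbb{Q}(\mu_3)$, the number $\Omega$ is an algebraic multiple of $\pi^{5/3}/(\Gamma(2/3)\zeta(2))$. This agrees with the residue of the cubic Kubota series which follows from \cite{Pa1}.

{\bf 2.} Under the hypothesis of Theorem~\ref{thm2}, part (2), equation \eqref{main} gives $\gamma\bar\gamma$ and equation \eqref{symmetry} gives $\gamma/\bar\gamma$. So the constant terms determine all the Whittaker coefficients up to one common sign. We have not determined this sign.

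{\bf 3.} Complex conjugation of functions interchanges the theta representations attached to an embedding of $\mu_n$ and to its inverse. The automorphism $\sigma$ is used only to identify these two representations. For fields without such an automorphism we do not know whether $\gamma/|\gamma|$ is algebraic.

\end{document}
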